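\documentclass[11pt]{article}
\usepackage[titletoc,title]{appendix}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\dr}{\mathrm{d}}
\newcommand{\sign}{\operatorname{sign}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\cb}{\mathrm{comb}}
\newcommand{\tB}{\widetilde B}

\begin{document}

\title{Spectral asymmetry from a triangulation:\\ a Cheeger--M\"uller theorem for the eta invariant}
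\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The eta invariant of curl, or of the odd signature operator, depends on a flat unitary bundle through the Atiyah--Patodi--Singer rho invariant. We prove that the rho invariant is equal to an explicit integral formed from the positive and negative spectral projections of a finite Hermitian matrix, which is read off from an arbitrary triangulation. This is an exact identity between real numbers. It holds in every odd dimension and for every unitary representation of the fundamental group, and it is the analogue for spectral asymmetry of the equality of analytic and Reidemeister torsion. With the von Neumann trace, the same integral gives the $L^2$ rho invariant of Cheeger and Gromov. The proof combines a combinatorial signature theorem for manifolds with boundary with a rigidity theorem for bordism invariants of flat bundles. As an application, Atiyah--Patodi--Singer rho invariants are computable in polynomial time.

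\medskip
{\bf 2020 MSC classes:} primary 58J28; secondary 57Q15, 57R20, 58J22, 58J50.
\end{abstract}

\tableofcontents

\section{Statement of the problem}

The spectral asymmetry of a Hermitian matrix is the trace of $P_+-P_-$, where $P_\pm$ are its positive and negative spectral projections. For a first order operator on a closed manifold this trace is undefined. Atiyah, Patodi and Singer \cite{APS1,APS2,APS3} replaced it by the \emph{eta invariant}, the value at $s=0$ of the analytic continuation of $\sum\sgn(\lambda)|\lambda|^{-s}$. Capoferri and Vassiliev \cite{CV1,CV2} have shown that, for curl on a 3-manifold, one can do without analytic continuation: the eta invariant is a regularised trace of $P_+-P_-$. Their projections still act in an infinite-dimensional space. In this paper we ask whether the eta invariant can be obtained, exactly, from the spectral projections of finite matrices.

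Let $Y$ be a closed oriented Riemannian manifold of dimension $2l-1$. We consider two kinds of coefficients $\alpha$.
\begin{enumerate}
\item[(F)] $\alpha$ is a flat unitary bundle of finite rank $N$, and $\tau$ denotes the ordinary trace.
\item[(L)] $\alpha$ is the flat bundle with fibre $\ell^2(G)$ associated with a normal $G$-covering, $\tau$ denotes the von Neumann trace, and $N:=1$.
\end{enumerate}
Let $\eta(Y,\alpha)$ be the eta invariant of the odd signature operator $D_\alpha$. In case (F) with $l=2$ this is the eta invariant of $\curl_\alpha=*\dr$ on coexact $\alpha$-valued 1-forms.

Suppose that $(Y,\alpha)$ bounds a compact oriented $(W,\alpha)$, with a product metric near $Y$ and the outward normal placed first. Let $\sign(W,\alpha)$ be the signature of the Hermitian form
\begin{equation}\label{form}
h(a,b):=i^{l^2}\langle a\cup\bar b,[W]\rangle
\end{equation}
on $H^l(W,Y;\alpha)$. In case (L) we use reduced cohomology and von Neumann dimensions. The signature theorem states that
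\begin{equation}\label{APS}
\sign(W,\alpha)=N\int_WL-\eta(Y,\alpha),
\end{equation}
where $L$ is the Hirzebruch form. See \cite[\S2]{APS2} for case (F), and \cite{Ram,LS} for case (L) with $l$ even. We fix the overall sign of $D_\alpha$ so that \eqref{APS} holds. The \emph{rho invariant}
\[
\rho(Y,\alpha):=\eta(Y,\alpha)-N\eta(Y,\C)
\]
is independent of the metric \cite{APS2,CG}.

Some multiple of $Y$ always bounds, so \eqref{APS} reduces $\eta(Y,\C)$ to a curvature integral and a signature. Flat bundles need not bound, and the difficulty lies in $\rho$. It is the companion of the Ray--Singer torsion \cite{RS}. For instance, in Witten's asymptotic formula for Chern--Simons theory \cite{Witten} the torsion enters the modulus of the contribution of a flat connection, and $\rho$ enters its phase. Cheeger \cite{Ch79} and M\"uller \cite{Mu} proved that analytic torsion equals Reidemeister torsion, which is computed from the finite matrices of a triangulation.

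For $\rho$ only partial results of this kind appear to be known. Its reduction modulo integers is topological \cite{APS3}. For finite holonomy it is a signature defect \cite{APS2}, and its jumps along paths of representations have a homological description \cite{FL}. It can be defined on piecewise flat manifolds, again by spectral analysis \cite{Ch83}, and it factors through an analytic structure group \cite{HR}. In case (L) it is an $L^2$ signature defect of a bounding manifold over an acyclic group containing $G$ \cite{CW,Cha}. The combinatorial formulae of \cite{RaSu,GM,Gai} concern signatures and Pontryagin classes. We know of no earlier formula which gives the real number $\rho(Y,\alpha)$ in terms of a triangulation of $Y$ for general $\alpha$.

\medskip

Let $T$ be a closed oriented combinatorial manifold of dimension $2l-1$, for example a smooth triangulation of $Y$. In its barycentric subdivision $T'$, give the barycentre of a $j$-simplex the \emph{colour} $j+1$. Each facet (top-dimensional simplex) $F$ of $T'$ has one vertex of each of the colours $1,\dots,2l$. Put $\epsilon(F)=1$ if ordering the vertices by colour gives the positive orientation, and $\epsilon(F)=-1$ otherwise.

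For a nonempty simplex $\sigma$ of $T'$, let $\alpha_\sigma$ be the space of parallel sections of $\alpha$ over its open star. If $\sigma\subset F$, restriction identifies $\alpha_\sigma$ with $\alpha_F$. The orthogonal sum $\bigoplus_\sigma\alpha_\sigma$ is the space of cochains of all degrees. For $t\in\R^{2l}$, let $t^\sigma$ be the product of the $t_c$ over the colours $c$ of $\sigma$, with $t^\emptyset=1$.

\begin{definition}
The \emph{asymmetry matrix} is the self-adjoint operator $B(t)$ on $\bigoplus_\sigma\alpha_\sigma$ given by
\begin{equation}\label{B}
(B(t)a,b):=\sum_F\epsilon(F)\sum_{\sigma\cup\sigma'=F}t^{\sigma\cap\sigma'}\,(a_\sigma,b_{\sigma'}).
\end{equation}
\end{definition}

Thus the entry of $B(t)$ at $(\sigma,\sigma')$ vanishes unless $\sigma\cup\sigma'$ is a facet, and is otherwise a signed monomial times a parallel transport.

For a self-adjoint $M$, let $P_+(M)$ and $P_-(M)$ be the spectral projections for $(0,\infty)$ and $(-\infty,0)$. If they depend smoothly on parameters, we define the $2l$-form
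\begin{equation}\label{omega}
\omega(M):=\frac1{l!}\Bigl(\frac{i}{4\pi}\Bigr)^{l}\,\tau\bigl[P_+(\dr P_+)^{2l}-P_-(\dr P_-)^{2l}\bigr].
\end{equation}
This is $2^{-l}$ times the difference of the Chern character forms $\ch_l$ of the two spectral bundles.

\begin{definition}
The \emph{combinatorial eta invariant} and the \emph{combinatorial rho invariant} are
\[
\eta_\cb(T,\alpha):=\int_{\R^{2l}\setminus\{0\}}\omega(B),\qquad
\rho_\cb(T,\alpha):=\eta_\cb(T,\alpha)-N\eta_\cb(T,\C).
\]
\end{definition}

The integral converges by Theorem~\ref{bound} below. Our goal is to prove that $\rho_\cb=\rho$.

\begin{remark}
Here is an illustration, not used in the proofs. Formula \eqref{B} makes sense for a circle divided into two edges. Choose a flat line bundle for which $-i\,\dr/\dr x$ has spectrum $a+\mathbb Z$ with $0<a<1/2$, and put $z=e^{2\pi ia}$. In the positive quadrant, $4\pi\omega(B)$ is the pull-back of hyperbolic area under the map
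\[
t\longmapsto\frac{zt_1^2+t_2^2}{t_1^2+t_2^2+t_1^2t_2^2}
\]
into the Klein disc. The image is the triangle with vertices $0,1,z$, whose area is $\pi-2\pi a$. The four quadrants contribute equally, so the integral is $1-2a$. This is the eta invariant of $-i\,\dr/\dr x$.
\end{remark}

\subsection*{Notation}
\addcontentsline{toc}{subsection}{Notation}

\begin{center}
\begin{tabular}{ll}
\hline
\textbf{Symbol}&\textbf{Description}\\ \hline
$B(t)$, $\tB(\theta)$&Asymmetry matrix \eqref{B} and its extension \eqref{tB} to the cube $Q$\\
$\mathcal C$; $I,J$&Ordered set of colours; subsets of it, called types\\
$E_I$&Cochains supported on simplices of type $I$\\
$F_I$, $X_I$&Face of $F$ of type $I$; subcomplex of $X$ spanned by the colours in $I$\\
$\omega(M)$&The form \eqref{omega}\\
$\|\cdot\|$, $\|\cdot\|_p$&Operator norm; $L^p$ norm with respect to $\tau$\\
$\Omega_*$&Oriented bordism\\ \hline
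\end{tabular}
\end{center}

\section{Main results}

Our main theorem identifies the analytic and combinatorial invariants.

\begin{theorem}\label{main}
Let $T$ be any smooth triangulation of a closed oriented manifold $Y$. Then
\[
\rho(Y,\alpha)=\rho_\cb(T,\alpha)
\]
in each of the following cases:
\begin{enumerate}[(a)]
\item $\dim Y$ is odd and $\alpha$ is any flat unitary bundle of finite rank;
\item $\dim Y=4k-1$ and $\alpha$ is associated with any normal covering.
\end{enumerate}
\end{theorem}

The theorem has the following features.
\begin{itemize}
\item It determines $\rho$ itself, including the integer part, which is where spectral flow enters.
\item It is exact for each triangulation. No limit over subdivisions is taken.
\item It makes no assumption on the fundamental group, the holonomy or the twisted cohomology. The formula involves neither a bounding manifold nor a path of connections.
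\end{itemize}

\begin{corollary}\label{curlcor}
Let $Y$ be a closed oriented Riemannian 3-manifold with a smooth triangulation $T$, and let $\alpha$ be a flat unitary bundle of rank $N$. Then
\[
\eta_{\curl_\alpha}(0)=N\eta_{\curl}(0)+\eta_\cb(T,\alpha)-N\eta_\cb(T,\C).
\]
In particular, $\eta_{\curl}(0)-\eta_\cb(T,\C)$ is multiplied by $d$ on passing to a $d$-fold covering.
\end{corollary}

The proof of Theorem~\ref{main} has three parts. The first is an estimate which is uniform in the bundle.

\begin{theorem}\label{bound}
The form $\omega(B)$ is smooth and absolutely integrable on $\R^{2l}\setminus\{0\}$. There is a constant $C_T$, depending only on $T$, such that $|\eta_\cb(T,\alpha)|\le C_TN$ for all $\alpha$ of kind \emph{(F)} or \emph{(L)}.
\end{theorem}

The second is a combinatorial counterpart of \eqref{APS}.

\begin{theorem}\label{signature}
Let $W$ be a compact oriented combinatorial $2l$-manifold with boundary $T$. There is a real number $\kappa(W)$ such that, for all $\alpha$ of kind \emph{(F)} or \emph{(L)} on $W$,
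\[
\sign(W,\alpha)=N\kappa(W)-\eta_\cb(T,\alpha).
\]
\end{theorem}

It follows that $\rho-\rho_\cb$ is a bordism invariant of flat bundles. This does not suffice, because the bordism groups of flat unitary bundles are not torsion groups. The third part closes the gap.

\begin{theorem}\label{rigidity}
Let $\Delta(Y,\alpha)$ be a real-valued invariant of closed oriented smooth $d$-manifolds with flat unitary bundles of finite rank. Suppose that
\begin{enumerate}[(i)]
\item $\Delta$ is additive under disjoint unions and vanishes if $(Y,\alpha)$ bounds;
\item $\Delta(Y,\C)=0$, and $\Delta(Y,\alpha\otimes\C^m)=m\Delta(Y,\alpha)$ for all $m$;
\item for each $Y$ there is $C_Y$ such that $|\Delta(Y,\alpha)|\le C_Y\operatorname{rank}\alpha$ for all $\alpha$.
\end{enumerate}
Then $\Delta=0$.
\end{theorem}

Finally, the formula can be evaluated efficiently.

\begin{theorem}\label{time}
Fix $l$ and a number field in $\C$. Let a smooth triangulation of $Y$ be given, together with the parallel transports of $\alpha$ along its edges as unitary matrices over this field. Then $\rho(Y,\alpha)$ can be computed with error at most $2^{-b}$ in time polynomial in $b$ and the length of the input.
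\end{theorem}

\subsection*{Structure of the paper}
\addcontentsline{toc}{subsection}{Structure of the paper}

Section~\ref{matrix} establishes the algebraic properties of the asymmetry matrix. Section~\ref{degeneracy} studies spectral projections near a point where the spectral gap closes, and proves Theorem~\ref{bound}. Theorems~\ref{signature} and~\ref{rigidity} are proved in Sections~\ref{sigsec} and~\ref{rigsec}, and Theorem~\ref{main} in Section~\ref{proofsec}. Section~\ref{remarks} contains concluding remarks. Theorem~\ref{time} is proved in Appendix~\ref{complexity}.

\section{The asymmetry matrix}\label{matrix}

In this section we relate the asymmetry matrix of a complex to those of its links, and we find its kernel at $t=0$.

We need \eqref{B} in slightly greater generality. A \emph{coloured complex} is a closed oriented pseudomanifold $X$ whose vertices are coloured by an ordered set $\mathcal C$, so that each facet has exactly one vertex of each colour. Facets sharing a face of codimension one then have opposite signs $\epsilon$. A \emph{coefficient system} consists of Hilbert spaces $\alpha_\sigma$, one for each simplex including the empty one, with compatible isometric embeddings $\alpha_\sigma\to\alpha_{\sigma'}$ for $\sigma\subset\sigma'$. Formula \eqref{B} defines $B(t)$, $t\in\R^{\mathcal C}$, on $\bigoplus\alpha_\sigma=\bigoplus_{I\subset\mathcal C}E_I$. For $T'$ we take $\alpha_\emptyset=0$.

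Put $t_c=\tan\theta_c$ and
\begin{equation}\label{tB}
\tB(\theta):=\Bigl(\prod_c\cos\theta_c\Bigr)B(t).
\end{equation}
This is a trigonometric polynomial on the closed cube $Q=[-\pi/2,\pi/2]^{\mathcal C}$, with the same projections $P_\pm$ as $B(t)$ in the interior.

Let $v$ be a vertex of colour $c$, and let $p$ be the number of colours preceding $c$. The link of $v$ is a coloured complex with signs $(-1)^p\epsilon(F)$ and coefficient system $\sigma\mapsto\alpha_{\sigma\cup v}$. We denote its matrix \eqref{tB} by $\tB_v$.

\subsection{Two factorisations}

\begin{lemma}\label{factor}
\begin{enumerate}[(a)]
\item Let $(Z_ta)_F:=\sum_{\sigma\subset F}t^\sigma a_\sigma$. If $t^{\mathcal C}:=\prod_ct_c\ne0$, then $B(t)=(t^{\mathcal C})^{-1}Z_t^*\epsilon Z_t$.
\item If $\theta_c\neq0$, then
\begin{equation}\label{link}
\tB(\theta)=(-1)^p\sin\theta_c\;R_c^*\Bigl(\bigoplus_v\tB_v\Bigr)R_c,\qquad
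(R_ca)_{v,\sigma}:=a_{\sigma\cup v}+\cot\theta_c\;a_\sigma,
\end{equation}
where $v$ runs over the vertices of colour $c$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $a\in E_I$ and $b\in E_J$ we have
\[
(\epsilon Z_ta,Z_tb)=t^It^J\sum_F\epsilon(F)(a_{F_I},b_{F_J}).
\]
If $I\cup J=\mathcal C$, this equals $t^{\mathcal C}(B(t)a,b)$. If a colour is missing from $I\cup J$, the facets differing only in the vertex of that colour cancel in pairs. This proves (a). Next, $Z_t$ is the composition of $t_cR_c$ with the corresponding maps for the links. Hence (a) gives (b) when all $t_c$ are finite and nonzero, and the general case follows by continuity.
\end{proof}

By (a), replacing each $t_c$ by $z_ct_c$ with $z_c\ne0$ replaces $B$ by
\begin{equation}\label{scale}
(z^{\mathcal C})^{-1}\Lambda_zB\Lambda_z,\qquad\text{where }\Lambda_z=z^I\text{ on }E_I.
\end{equation}

\subsection{The kernel at the origin}

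The operator $B(0)$ maps $E_I$ to $E_{\mathcal C\setminus I}$, so its kernel is graded by type.

\begin{lemma}\label{kernel}
Let $K$ be a coloured complex which is a combinatorial manifold away from at most one distinguished vertex $o$, of the first colour. Let $\alpha$ be a flat bundle on $K\setminus o$, and put $\alpha_o=0$. Let $W_0$ be the subcomplex spanned by the vertices other than $o$. For $I\ne\emptyset,\mathcal C$, the kernel of $B(0)$ in $E_I$ consists of the restrictions to $K_I$ of the $(|I|-1)$-cocycles
\begin{itemize}
\item of the pair $(K,o)$, if $I$ contains the first colour;
\item of $W_0$, if it does not.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\mathcal C=I\sqcup J$ with the first colour in $I$. The complement of either of $K_I$, $K_J$ deformation retracts onto the other. By Poincar\'e--Lefschetz duality with local coefficients, the cap product with $[K]$ gives isomorphisms
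\[
H^{|I|}(K,K_I)\cong H_{|J|-1}(K_J),\qquad H^{|J|}(W_0,K_J)\cong H_{|I|-1}(K_I,o).
\]
Here homology and cohomology are unreduced, also in case (L). The groups on the right are in top degree, so they are subspaces of $E_J$ and $E_I$.

Compute cap products by the Alexander--Whitney formula, listing the colours of $I$ before those of $J$. For $a\in E_I$ or $a\in E_J$, extended by zero, we obtain $[K]\cap\delta a=\pm B(0)a$. Hence $B(0)a=0$ exactly when the class of $a$ is annihilated by the connecting homomorphism of the triple $(K,K_I,o)$, respectively of the pair $(W_0,K_J)$. By exactness, this means that $a$ extends to a cocycle.
\end{proof}

\subsection{The spectral gap}

We say that a self-adjoint operator $M$ \emph{has gap} $\gamma$ if its spectrum does not meet $\{0<|\mu|<\gamma\}$. Zero may be an eigenvalue. If $MAM=M$ for a bounded $A$, then $M$ has gap $1/\|A\|$. Indeed, a spectral projection $e$ of $M$ satisfies $\|Me\|\le\|Me\|^2\|A\|$. Conversely, if $M$ has gap $\gamma$, its pseudoinverse is such an $A$, of norm at most $1/\gamma$. Therefore, if $R$ has a right inverse of norm at most $k$ and $M$ has gap $\gamma$, then $R^*MR$ has gap $\gamma/k^2$.

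For a coloured combinatorial sphere $S$, let $\tB^S$ be the matrix for the constant system $\alpha_\sigma=\C$, the empty simplex included.

\begin{lemma}\label{sphere}
At every point of $Q$, the rank of $\tB^S$ equals the number $f$ of facets of $S$.
\end{lemma}

\begin{proof}
By Lemma~\ref{factor}(a) and semicontinuity, the rank never exceeds $f$. The rank of $B(0)$ on $E_I$ is $\dim\widetilde H^{|I|-1}(S_I)$. This follows from Lemma~\ref{kernel} for $I\ne\emptyset,\mathcal C$, and both numbers equal $1$ otherwise. By Alexander duality $S_I$ has no reduced cohomology in lower degrees, so
\[
\dim\widetilde H^{|I|-1}(S_I)=\sum_{J\subset I}(-1)^{|I\setminus J|}\dim E_J .
\]
The sum of these numbers over $I$ is $\dim E_{\mathcal C}=f$. Thus the rank is $f$ near $t=0$, and by \eqref{scale} it is $f$ for all finite $t$. On $\partial Q$ the claim follows from \eqref{link} by induction on $|\mathcal C|$, the case $\mathcal C=\emptyset$ being trivial.
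\end{proof}

\begin{corollary}\label{gap}
Suppose that, for every vertex $v$ of colour $c$, the link is a combinatorial sphere and its coefficient system is constant. Then $\tB(\theta)$ has gap $\gamma|\theta_c|$, where $\gamma>0$ depends only on the complex.
\end{corollary}

\begin{proof}
By Lemma~\ref{sphere} and compactness, the operators $\tB_v=\tB^{\lk v}\otimes1$ have a uniform gap. The map $R_c$ has an isometric right inverse, namely the inclusion of the simplices containing the colour $c$. Now apply \eqref{link}.
\end{proof}

\begin{remark}
For a sphere, \eqref{B} is the Gorenstein pairing on the Stanley--Reisner ring modulo the relations $\sum_{v\text{ of colour }c}x_v=t_c$, and Lemma~\ref{sphere} expresses its nondegeneracy \cite{St}. Lemma~\ref{kernel} is a relative, twisted version of the description of socles of face rings of manifolds by Novik and Swartz \cite{NS}.
\end{remark}

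\section{Spectral projections near a degeneracy}\label{degeneracy}

In this section we examine families whose gap closes linearly. All operators are finite matrices in case (F), and matrices over the group von Neumann algebra in case (L). For bounded families, strong convergence implies convergence in $\|\cdot\|_2$.

Wherever a smooth family $M$ has a locally uniform gap, $P_\pm(M)$ are smooth and $\omega(M)$ is closed, by Chern--Weil theory. The form $\omega$ is additive under constant orthogonal decompositions. It is unchanged by constant unitary conjugations and by multiplication of $M$ by positive functions, and $\omega(-M)=-\omega(M)$. In particular,
\begin{equation}\label{chiral}
\omega(M)=0\quad\text{if $M$ anticommutes with a constant unitary operator.}
\end{equation}
If $M$ has gap $\gamma$, the derivative of $P=P_+(M)$ in the direction $A$ is
\begin{equation}\label{DP}
\mathcal D[A]=V+V^*,\qquad V=\int_0^\infty e^{-sM}PA(1-P)e^{sM}\,\dr s .
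\end{equation}
Hence $\|\mathcal D[A]\|_p\le2\|A\|_p/\gamma$ for $1\le p\le\infty$, and $\mathcal D[M]=0$.

\subsection{A uniform estimate}

Put $g_\delta(\mu):=\min(1,\delta/|\mu|)$ for $\mu\ne0$, and $g_\delta(0):=0$.

\begin{lemma}\label{tail}
Let $M(x)$, $x\in\R^{2l}$, $|x|\le1$, be a smooth self-adjoint family with gap $\gamma|x|$, whose first and second derivatives have norm at most $k$. Put $M_0=M(0)$. Then
\[
\int_{0<|x|<\delta}|\omega(M)|\le C\bigl(\delta\,\tau(1)+\tau(g_\delta(M_0))\bigr),\qquad0<\delta\le1,
\]
where $C$ is bounded by a polynomial in $k$ and $1/\gamma$ depending only on $l$.
\end{lemma}

\begin{proof}
Use polar coordinates $x=ru$. By \eqref{DP}, the derivatives of $P=P_+(M)$ in $u$ are bounded in operator norm. By symmetry between $P_+$ and $P_-$, it therefore suffices to estimate $\int_0^\delta\|\partial_rP\|_1\,\dr r$. Since $r\partial_rM=M-M_0+O(r^2)$, we have
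\begin{equation}\label{radial}
r\,\partial_rP=-\mathcal D[M_0]+O(r)
\end{equation}
in operator norm.

Let $e$ be the spectral projection of $M_0$ for $[\mu,2\mu)$, where $\mu>0$, and let $e'$ be that of $M$ for $(-\infty,\mu/2]$. The operator $e'e$ satisfies
\[
M(e'e)-(e'e)M_0=e'(M-M_0)e,
\]
and the two spectra involved are separated by $\mu/2$. Hence $\|e'e\|\le Cr/\mu$. It follows that
\[
\|e(1-P)e^{sM}\|\le C\frac r\mu,\qquad
\|e^{-sM}Pe\|\le e^{-s\mu/2}+C\frac r\mu\,e^{-s\gamma r}.
\]
Inserting these bounds in \eqref{DP} gives $\|\mathcal D[M_0e]\|_1\le C\tau(e)\,r/\mu$. If $e$ is the projection for $(-2\mu,-\mu]$, the same argument gives
\[
\|e^{-sM}Pe\|\le C\frac r\mu\,e^{-s\gamma r},\qquad
\|e(1-P)e^{sM}\|\le e^{-s\mu/2}+C\frac r\mu,
\]
with the same conclusion. In both cases \eqref{DP} also gives $\|\mathcal D[M_0e]\|_1\le C\tau(e)\,\mu/r$. Finally,
\[
\int_0^\delta\min\Bigl(\frac r\mu,\frac\mu r\Bigr)\frac{\dr r}r\le2g_\delta(\mu).
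\]
Summing over the dyadic intervals of both signs and using \eqref{radial} proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{bound}]
Corollary~\ref{gap} applies to every colour of $T'$, so $\tB(\theta)$ has gap $\gamma|\theta|$ on $Q$, with $\gamma$ independent of $\alpha$. The norms of the derivatives of $\tB$ are also bounded independently of $\alpha$, because parallel transport is unitary. Moreover, $\tau(1)$ is $N$ times the number of nonempty simplices of $T'$. For $|\theta|\ge1$ the integrand is therefore bounded by $C_TN$. For $|\theta|<1$ apply Lemma~\ref{tail} with $\delta=1$.
\end{proof}

\subsection{The limiting projections}

\begin{lemma}\label{limit}
Let $M_r(u)=r^{-1}M_0+M'(u)+O(r)$ as $r\to0^+$, in the $C^1$ norm with respect to a parameter $u$. Suppose that $M_r(u)$ has gap $\gamma$, independently of $r$ and $u$. Let $\Pi$ be the projection onto $\ker M_0$, and put $M_1:=\Pi M'\Pi$. Then $M_1$ has gap $\gamma$, and
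\[
P_\pm(M_r)\to P_\pm(M_0)+P_\pm(M_1),\qquad\dr P_\pm(M_r)\to\dr P_\pm(M_1)
\]
boundedly and strongly.
\end{lemma}

\begin{proof}
For $z\notin\R$ and a vector $v$, the vectors $w_r=(M_r-z)^{-1}v$ are bounded and $M_0w_r\to0$. So any weak limit $w$ lies in $\ker M_0$ and solves $(M_1-z)w=\Pi v$. We have $\operatorname{Im}(w_r,v)=\operatorname{Im}z\,\|w_r\|^2$, and the same identity holds for $w$. Hence the convergence is strong:
\begin{equation}\label{resolvent}
(M_r-z)^{-1}\to(M_1-z)^{-1}\Pi .
\end{equation}
Consequently $\phi(M_r)\Pi\to\phi(M_1)\Pi$ for every bounded continuous function $\phi$. This shows that $M_1$ has gap $\gamma$ and, because of the gap, that $P_\pm(M_r)\Pi\to P_\pm(M_1)$.

Next, $rM_r\to M_0$ in norm, and $M_0$ has no kernel on the range of $1-\Pi$. Hence $P_\pm(M_r)(1-\Pi)\to P_\pm(M_0)$ strongly.

Finally, $\dr P_\pm(M_r)$ is a constant multiple of the integral of $(M_r-z)^{-1}\,\dr M_r\,(M_r-z)^{-1}$ along the line $\operatorname{Re}z=\pm\gamma/2$. The integrand is $O(|z|^{-2})$ uniformly in $r$, so \eqref{resolvent} and dominated convergence give the last claim.
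\end{proof}

The next lemma allows us to apply Stokes' theorem across a line of degeneracies.

\begin{lemma}\label{tube}
Let $A(x)$ satisfy the hypotheses of Lemma~\ref{tail}, and let $\Gamma$ be a unitary involution with $\Gamma A(x)\Gamma=A(-x)$. Let $U(y)$, $y_0\le y\le y_1$, be a smooth family of invertible operators commuting with $\Gamma$. Put $M(y,x):=U(y)^*A(x)U(y)$. Then
\[
\lim_{r\to0^+}\int_{[y_0,y_1]\times\{|x|=r\}}\omega(M)=0 .
\]
\end{lemma}

\begin{proof}
Write $x=ru$. We have $\partial_yM=X^*M+MX$ with $X=U^{-1}\partial_yU$. In a spectral representation of $M$, the operator $\mathcal D[\partial_yM]$ is obtained from $X$ and $X^*$ by the multipliers $\mu/(\mu-\nu)$ and $\nu/(\mu-\nu)$, where $\mu>0\ge\nu$. These have modulus at most $1$. Hence $\|\partial_yP_\pm\|_2$ is bounded uniformly in $r$.

On the cylinder we can write
\[
\tau[P_\pm(\dr P_\pm)^{2l}]=\dr y\wedge\tau[\partial_yP_\pm\,\Phi_\pm],
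\]
where $\Phi_\pm$ is a sum of products of $P_\pm$ with $2l-1\ge1$ factors $\dr_uP_\pm$. Apply Lemma~\ref{limit} to $r^{-1}M(y,ru)$ for each $y$. It shows that $\Phi_\pm$ converges boundedly and strongly to the same expression $\Phi_\pm'$ formed from $P_\pm(M_1)$. In particular $\Phi'_\pm=\Pi\Phi'_\pm\Pi$. The involution $\Gamma$ commutes with $M(y,0)$ and anticommutes with $M_1$. Hence
\[
\Phi'_-=\Gamma\Phi_+'\Gamma,\qquad P_+-\Gamma P_-\Gamma\to\Sigma(y):=\sgn M(y,0).
\]
By the uniform bound on the derivatives, $\Sigma$ is Lipschitz in $\|\cdot\|_2$, and $\partial_y(P_+-\Gamma P_-\Gamma)\to\partial_y\Sigma$ weakly. So the limit in question is a constant multiple of $\int\dr y\wedge\tau[\partial_y\Sigma\;\Phi_+']$.

It remains to note that $\Pi(\partial_y\Sigma)\Pi=0$ almost everywhere. Indeed, $\Sigma^3=\Sigma$ and $\Sigma(y)\Pi(y)=0$, so
\[
\Pi(y)\Sigma(y')\Pi(y)=\Pi(y)\bigl(\Sigma(y')-\Sigma(y)\bigr)\Sigma(y')\bigl(\Sigma(y')-\Sigma(y)\bigr)\Pi(y),
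\]
and the right-hand side is $O(|y'-y|^2)$ in $\|\cdot\|_1$.
\end{proof}

\section{The combinatorial signature theorem}\label{sigsec}

This section is devoted to the proof of Theorem~\ref{signature}. We compute the flux of $\omega$ through the boundary of a $(2l+1)$-dimensional cube in two ways: on its faces, and at its centre.

Attach to $W$ the cone over $T$, with apex $o$. Let $K$ be the barycentric subdivision of the result, coloured by dimension, so that $\mathcal C=\{0,\dots,2l\}$. Extend $\alpha$ to $K\setminus o$ and put $\alpha_o=\alpha_\emptyset=0$. The link of $o$ is $T'$ with the opposite orientation, and the other links are spheres. The subcomplex $W_0$ of Lemma~\ref{kernel} is $W$ with a collar attached, and $H^*(K,o;\alpha)=H^*(W,T;\alpha)$.

Write $\theta=(\theta_0,\theta')$. By Corollary~\ref{gap}, $\tB(\theta)$ has gap $\gamma|\theta'|$. Thus $\omega(\tB)$ is smooth and closed off the axis $\theta'=0$. Let $\Gamma$ act on $E_I$ by $(-1)^{|I\setminus\{0\}|}$. Since the number of nonzero colours is even,
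\[
\Gamma\tB(\theta_0,\theta')\Gamma=\tB(\theta_0,-\theta').
\]

\subsection{The faces of the cube}

By \eqref{link}, on the face $\theta_c=\pm\pi/2$ the operator $\tB$ is the orthogonal sum of zero and of $\pm(-1)^c\tB_v$ over the vertices $v$ of colour $c$. The boundary orientation of this face is $\pm(-1)^c$ times the standard one. The two signs cancel, and so
\begin{equation}\label{faces}
\int_{\partial Q}\omega(\tB)=2N\kappa(W)-2\eta_\cb(T,\alpha),\qquad
\kappa(W):=\sum_{v\ne o}\int_{[-\pi/2,\pi/2]^{2l}}\omega(\tB^{\lk v}).
\end{equation}
The number $\kappa(W)$ does not depend on $\alpha$. It remains to prove that the left-hand side equals $2\sign(W,\alpha)$.

\subsection{Shrinking the cube}

For $\theta_0\ne0$, formula \eqref{link} can be written as
\begin{equation}\label{axis}
\tB(\theta)=\sin\theta_0\;U(\theta_0)^*A(\theta')U(\theta_0),\qquad A:=\bigoplus_v\tB_v\oplus0 .
\end{equation}
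Here $v$ runs over the vertices of colour $0$, and $U$ is the unipotent operator whose two components are $R_0$ and the projection onto the types not containing $0$. It commutes with $\Gamma$. Apply Stokes' theorem to $Q\setminus rQ$ with thin tubes around the axis removed. By Lemmata~\ref{tail} and~\ref{tube},
\begin{equation}\label{shrink}
\int_{\partial Q}\omega(\tB)=\int_{\theta\in\partial Q}\omega\bigl(r^{-1}\tB(r\theta)\bigr),\qquad0<r\le1 .
\end{equation}

Let $\Pi$ be the projection onto $\ker B(0)$, let $B'(\theta)$ be the part of $B$ linear in its argument, and put $B_1:=\Pi B'\Pi$. We let $r\to0^+$ in \eqref{shrink}. Away from the two poles $\theta'=0$, Lemma~\ref{limit} shows that the integrand converges boundedly to $\omega(B_1)$, and that $B_1$ has gap $\gamma|\theta'|$.

Near the poles we apply Lemma~\ref{tail} to $M(x)=r^{-1}\tB(\pm r\pi/2,rx)$. Its hypotheses hold uniformly in $r$. By \eqref{axis}, the supports of $M(0)$ and $A(0)$ have the same trace. Moreover, $\pm r^{-1}\sin(r\pi/2)A(0)$ is a compression of $M(0)$, and $r^{-1}\sin(r\pi/2)\ge1$. So the singular values of $M(0)$ dominate those of $A(0)$, and
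\[
\tau(g_\delta(M(0)))\le\tau(g_\delta(A(0))).
\]
The right-hand side tends to zero with $\delta$. Thus small discs around the poles contribute little, uniformly in $r$, and
\begin{equation}\label{centre}
\int_{\partial Q}\omega(\tB)=\int_{\partial Q}\omega(B_1).
\end{equation}

\subsection{The linearisation at the centre}

The operator $B'$ pairs $E_I$ with $E_J$ only if $I\cup J=\mathcal C$ and $|I\cap J|=1$. In that case $|I|+|J|=2l+2$. On the types with $|I|\ne l+1$ the operator $B_1$ therefore anticommutes with $\sgn(|I|-l-1)$, and by \eqref{chiral} these types do not contribute. Let $\mathcal K$ be the part of $\ker B(0)$ with $|I|=l+1$.

Let $e_0,\dots,e_{2l}$ be the standard basis of $\C^{\mathcal C}$, let $e_I$ be the increasing exterior products, and let $\iota_\theta$ denote contraction with $\theta$. Define a family of Hermitian forms on $\Lambda^{l+1}\C^{\mathcal C}$ by
\[
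\mathbb B(\theta)(\xi,\zeta):=i^{-l^2}\,\frac{\xi\wedge\iota_\theta\bar\zeta}{e_{\mathcal C}},\qquad
\mathbb B(\theta)=\sum_c\theta_c\mathbb B_c .
\]
Let $\mathcal Z$ be the sum, over the types with $|I|=l+1$, of the spaces of $l$-cocycles named in Lemma~\ref{kernel}. We write its elements as sums of terms $a\otimes e_I$. By that lemma, restriction to $K_I$ defines a bounded surjection $\mathcal Z\to\mathcal K$. We claim that $B_1$ pulls back to
\begin{equation}\label{pullback}
(a\otimes e_I,\,b\otimes e_J)\longmapsto h(a,b)\,\mathbb B(\theta)(e_I,e_J).
\end{equation}
Here $h$ is the pairing \eqref{form}, which is defined as soon as one of the two classes is relative. If neither is, then $0\notin I\cup J$ and the expression is read as zero.

Both sides of the claim vanish unless $I\cup J=\mathcal C$ and $I\cap J=\{c\}$. By Hermitian symmetry we may assume that $0\in I$. The value of $B_1$ is then
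\[
\theta_c\sum_F\epsilon(F)(a_{F_I},b_{F_J}).
\]
Reorder the colours as $I\setminus c,\;c,\;J\setminus c$. The sum becomes the Alexander--Whitney formula for $\langle a\cup\bar b,[K]\rangle$, multiplied by the signs of the three induced permutations of $I$, $J$ and $\mathcal C$. The same product of signs occurs in $e_I\wedge\iota_\theta e_J=\pm\theta_c\,e_{\mathcal C}$. This proves \eqref{pullback}.

The form \eqref{pullback} depends only on reduced cohomology classes. Let $H$ be the reduced cohomology $H^l(W,T;\alpha)$. By Lefschetz duality we may identify the reduced $H^l(W;\alpha)$ with $H$ so that the pairing $h$ between them becomes the inner product of $H$. Let $\mathcal I$ be the self-adjoint operator representing $h$ on $H\times H$, so that $\sign(W,\alpha)=\tau(\sgn\mathcal I)$. Then \eqref{pullback} is also the pull-back of
\begin{equation}\label{model}
B_2(\theta):=\theta_0\,\mathcal I\otimes\mathbb B_0+\sum_{c\ne0}\theta_c\,1\otimes\mathbb B_c
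\end{equation}
under a bounded surjection $\mathcal Z\to H\otimes\Lambda^{l+1}\C^{\mathcal C}$.

Discard from each of $B_1|_{\mathcal K}$ and $B_2$ the subspace annihilated for all $\theta$. This does not affect $\omega$. By the open mapping theorem, the two families are now congruent by a constant invertible operator which preserves types. Polar decomposition joins this operator to a unitary one through invertible operators which preserve types, and hence commute with $\Gamma$. Stokes' theorem on $[0,1]\times\partial Q$, with Lemmata~\ref{tail} and~\ref{tube} at the poles, now gives
\begin{equation}\label{B1B2}
\int_{\partial Q}\omega(B_1)=\int_{\partial Q}\omega(B_2).
\end{equation}

\subsection{The model family}

\begin{lemma}\label{charge}
We have $\int_{S^{2l}}\omega(\mathbb B)=2$.
\end{lemma}

\begin{proof}
For $|\theta|=1$, the kernel of $\mathbb B(\theta)$ is $\Lambda^{l+1}\theta^\perp$. Its orthogonal complement is $\theta\wedge\Lambda^l\theta^\perp$, and there the form is $i^{-l^2}\xi\wedge\bar\zeta/\mathrm{vol}$. So the spectral bundles $V_\pm$ are the two halves of $\Lambda^lTS^{2l}\otimes\C$ determined by the Hodge star.

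Let $\pm x_1,\dots,\pm x_l$ be the formal roots of $TS^{2l}\otimes\C$. The form is positive on the line of weight $x_1+\dots+x_l$. It changes sign whenever one $x_j$ is replaced by $-x_j$, and all other weights occur equally in $V_+$ and $V_-$. Hence, as in \cite[\S6]{AS},
\[
\ch V_+-\ch V_-=\prod_j(e^{x_j}-e^{-x_j}).
\]
The component of degree $2l$ is $2^l$ times the Euler class, which integrates to $2$.
\end{proof}

By the spectral theorem, \eqref{model} is a direct integral of the families $\mathbb B(\lambda\theta_0,\theta')$, with $\lambda$ running over the spectrum of $\mathcal I$. For $\lambda\ne0$, the map sending $\theta\in\partial Q$ to the direction of $(\lambda\theta_0,\theta')$ is a homeomorphism onto $S^{2l}$ of degree $\sgn\lambda$, smooth on each face. For $\lambda=0$ its image has dimension $2l-1$. By Lemma~\ref{charge} and Fubini's theorem,
\[
\int_{\partial Q}\omega(B_2)=2\,\tau(\sgn\mathcal I)=2\sign(W,\alpha).
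\]
Together with \eqref{faces}, \eqref{centre} and \eqref{B1B2}, this proves Theorem~\ref{signature}. \qed

\section{Rigidity of bordism invariants}\label{rigsec}

The idea of this section is that a bordism invariant depends polynomially on the exponent of a tensor power, whereas a bounded polynomial is constant.

\begin{proof}[Proof of Theorem~\ref{rigidity}]
We may assume that $Y$ is connected. Let $\alpha$ have rank $N$, and put
\[
u_j:=N^{-j}\Delta(Y,\alpha^{\otimes j}),\qquad j=0,1,2,\dots
\]
By (iii) this sequence is bounded, and by (ii) we have $u_0=0$.

Let $X=K(\pi_1Y,1)$, let $f:Y\to X$ be the classifying map, and let $q=d+1$. For $S\subset\{1,\dots,q\}$, let $f_S:Y\to X^q\times X$ be equal to $f$ in the coordinates belonging to $S$ and in the last coordinate, and constant in the others. We claim that
\begin{equation}\label{alternating}
\sum_S(-1)^{|S|}[Y,f_S]=0\quad\text{in }\Omega_d(X^q\times X)\otimes\mathbb Q .
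\end{equation}
Let $p_k$ be the endomorphism of this group induced by collapsing the $k$th factor to its base point. Up to sign, the left-hand side of \eqref{alternating} is $\prod_{k=1}^q(1-p_k)[Y,f_{\{1,\dots,q\}}]$. Rational bordism is naturally isomorphic to the tensor product of rational homology with $\Omega_*(\mathrm{pt})$. By the K\"unneth formula, the image of $\prod(1-p_k)$ is therefore
\[
\widetilde H_*(X;\mathbb Q)^{\otimes q}\otimes H_*(X;\mathbb Q)\otimes\Omega_*(\mathrm{pt}).
\]
This vanishes in degrees less than $q$, which proves \eqref{alternating}.

Fix $j$, and consider on $X^q\times X$ the external tensor product of $q$ copies of $\alpha$ and of $\alpha^{\otimes j}$. By (i), evaluating $\Delta$ on pull-backs of this flat bundle defines a homomorphism $\Omega_d(X^q\times X)\to\R$. The pull-back by $f_S$ is $\alpha^{\otimes(j+|S|)}\otimes\C^{N^{q-|S|}}$. Hence \eqref{alternating} and (ii) give
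\[
\sum_{k=0}^q(-1)^k\binom qk u_{j+k}=0\qquad\text{for all }j\ge0 .
\]
Thus $u_j$ is a polynomial in $j$. Being bounded, it is constant, and so $\Delta(Y,\alpha)=Nu_1=Nu_0=0$.
\end{proof}

The analytic invariant satisfies condition (iii). The argument is that of Cheeger and Gromov \cite{CG}, and we recall it.

\begin{lemma}\label{anbound}
For each $Y$ there is $C_Y$ such that $|\rho(Y,\alpha)|\le C_YN$ for all flat unitary bundles $\alpha$ of rank $N$.
\end{lemma}

\begin{proof}
Assume that $Y$ is connected, fix a metric, and put
\[
\phi(s):=\Tr\bigl(D_\alpha e^{-sD_\alpha^2}\bigr)-N\Tr\bigl(D_\C e^{-sD_\C^2}\bigr).
\]
Express the two kernels as sums over $\pi_1Y$ of the corresponding kernel on the universal covering. The terms of the identity element cancel. The other terms carry coefficients $\operatorname{tr}\alpha(g)-N$ of modulus at most $2N$. The Gaussian estimates of \cite{CGT} and the at most exponential growth of $\pi_1Y$ give $|\phi(s)|\le CNe^{-1/(Cs)}$ for $0<s\le1$. In particular,
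\[
\rho(Y,\alpha)=\pi^{-1/2}\int_0^\infty s^{-1/2}\phi(s)\,\dr s,
\]
and the interval $(0,1]$ contributes at most $CN$.

For an eigenvalue $\lambda$ we have $\int_1^\infty s^{-1/2}|\lambda|e^{-s\lambda^2}\dr s\le\sqrt\pi\,e^{-\lambda^2}$. So the rest of the integral is at most $\Tr e^{-D_\alpha^2}+N\Tr e^{-D_\C^2}$. The same expansion over $\pi_1Y$ bounds this by $CN$.
\end{proof}

\section{Proof of Theorem~\ref{main}}\label{proofsec}

Put $\Delta(Y,T,\alpha):=\rho(Y,\alpha)-\rho_\cb(T,\alpha)$. This is additive under disjoint unions and changes sign with the orientation.

Suppose that $(Y,\alpha)$ bounds a smooth $(W,\alpha)$. The triangulation $T$ extends to a smooth triangulation of $W$ \cite[Theorem~10.6]{Munkres}. Formula \eqref{APS} and Theorem~\ref{signature} give
\[
\rho(Y,\alpha)=N\sign(W,\C)-\sign(W,\alpha)=\rho_\cb(T,\alpha).
\]
Hence $\Delta$ vanishes on boundaries. Taking $W=Y\times[0,1]$ shows that $\Delta$ is independent of $T$.

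(a) We have just verified condition (i) of Theorem~\ref{rigidity}. Condition (ii) follows from the definitions. Condition (iii) follows from Theorem~\ref{bound} and Lemma~\ref{anbound}. Hence $\Delta=0$.

(b) Here we follow Chang and Weinberger \cite{CW}. Embed the covering group $G$ in an acyclic group $G'$ \cite{BDH}. The induced $G'$-covering is a disjoint union of copies of the given one, so the von Neumann traces defining $\rho$ and $\rho_\cb$ are unchanged. Since $G'$ is acyclic, $\Omega_{4k-1}(BG')=\Omega_{4k-1}(\mathrm{pt})$, which is a finite group. Thus a multiple of $Y$ bounds over $BG'$, and $\Delta=0$. \qed

\medskip

Corollary~\ref{curlcor} is the case $l=2$ of (a). For its last assertion, take for $\alpha$ the direct image of the trivial line bundle of the covering. Its twisted curl and its asymmetry matrix are the untwisted ones of the covering.

\section{Concluding remarks}\label{remarks}

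Theorem~\ref{rigidity} characterises the rho invariant by three properties. It is additive in the sense of (i) and (ii), it equals the signature defect on boundaries, and it grows at most linearly with the rank. Any other construction with these properties must give the same number.

If the holonomy of $\alpha$ is algebraic, the form $\pi^l\omega(B)$ has algebraic coefficients defined over $\overline{\mathbb Q}$. So $\pi^l\rho(Y,\alpha)$ is a period in the sense of Kontsevich and Zagier. We do not obtain any irrationality statement about these numbers.

Theorem~\ref{main} compares the analytic and combinatorial eta invariants up to the term $N\bigl(\eta(Y,\C)-\eta_\cb(T,\C)\bigr)$, which depends on the metric and the triangulation. If $Y=\partial W$, then \eqref{APS} and Theorem~\ref{signature} show that the difference in brackets equals $\int_WL-\kappa(W)$. We have not expressed it as an explicit integral over $Y$ itself. Our method also says nothing about Dirac operators, whose kernels are not topological.

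\begin{appendices}

\section{Proof of Theorem~\ref{time}}\label{complexity}

By Theorem~\ref{main} it suffices to approximate $\eta_\cb(T,\alpha)$. We write $\mathrm{poly}$ for any quantity bounded by a polynomial in $b$ and the length of the input.

\medskip\noindent\emph{Step 1: lower bounds.}
Let $S$ be a vertex link, with $m$ colours and $f$ facets. By Lemma~\ref{factor}(a), the product of the nonzero eigenvalues of its matrix $B(t)$ is $\pm(t^{\mathcal C})^{-f}\det(Z_tZ_t^*)$. By the Cauchy--Binet formula, the modulus of the corresponding product for $\tB^S$ is a polynomial in $|\sin\theta_c|$ and $\cos\theta_c$ with nonnegative integer coefficients. It is homogeneous of degree $f$ in each such pair.

By Lemma~\ref{sphere}, this polynomial does not vanish at the points where every $\theta_c$ is $0$ or $\pi/2$. So it contains all the monomials $\prod_c(|\sin\theta_c|^f\text{ or }\cos^f\theta_c)$, and it is at least $2^{-mf/2}$ everywhere. Hence the constant $\gamma$ of Corollary~\ref{gap} is at least $2^{-\mathrm{poly}}$.

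For $T'$ itself, the product of the nonzero eigenvalues of $B(0)$ is a nonzero element of a fixed number field, of polynomial bit length. So each of these eigenvalues has modulus at least $2^{-\mathrm{poly}}$.

\medskip\noindent\emph{Step 2: truncation.}
By Step 1 and Lemma~\ref{tail}, a ball of radius $2^{-\mathrm{poly}}$ about the origin contributes at most $2^{-b-2}$. Outside this ball, the integrand on $Q$ is bounded by $2^{\mathrm{poly}}$. Up to an error $2^{-b-1}$ we may therefore integrate over $2^{-k}\le|t_c|\le2^k$, with $k=\mathrm{poly}$. This region is a union of polynomially many boxes $t_c=t_c^0z_c$, $z\in[1,2]^{2l}$. By \eqref{scale}, on such a box $B(t)$ is a positive multiple of
\[
A(z):=\Lambda_zM\Lambda_z,\qquad M:=B(t^0).
\]
Here $\|M\|\le2^{\mathrm{poly}}$, and $M$ has gap $\gamma_0\ge2^{-\mathrm{poly}}$.

\medskip\noindent\emph{Step 3: analyticity.}
On a fixed complex neighbourhood of $[1,2]^{2l}$, the real parts of the diagonal matrices $\Lambda_z^{\pm2}$ are bounded below by a positive constant. For real $\mu\ne0$ we have $A-i\mu=\Lambda_z(M-i\mu\Lambda_z^{-2})\Lambda_z$. Taking the imaginary part of the quadratic form of the middle factor gives $\|(A-i\mu)^{-1}\|\le C/|\mu|$.

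If $v$ is in the range of $M$, the orthogonal projection of $\Lambda_z^2v$ onto that range has norm at least $\|v\|/C$. So $A$ is bounded below by $\gamma_0/C$ on its own range. Since $\|A^2(A^2+\mu^2)^{-1}\|\le C$, we obtain
\[
\|A(A^2+\mu^2)^{-1}\|\le C\min\bigl(\gamma_0^{-1},\,\|M\|\mu^{-2}\bigr).
\]
Hence
\[
\sgn A(z)=\frac2\pi\int_0^\infty A(A^2+\mu^2)^{-1}\,\dr\mu
\]
extends holomorphically to this neighbourhood, with norm at most $2^{\mathrm{poly}}$.

\medskip\noindent\emph{Step 4: quadrature.}
By Step 3, Chebyshev interpolation of degree $\mathrm{poly}$ approximates $\sgn A$ on the box, in the $C^1$ norm, to any required accuracy $2^{-\mathrm{poly}}$. The values at the nodes are obtained by the iteration $X\mapsto(3X-X^3)/2$, started from $A$ rescaled to norm at most $1$. It reaches this accuracy in $\mathrm{poly}$ steps. Each step amplifies errors by a bounded factor, so polynomially many bits suffice. Finally, $P_\pm=\tfrac12\bigl((\sgn A)^2\pm\sgn A\bigr)$, and substituting the interpolant in \eqref{omega} gives a polynomial form which can be integrated exactly. \qed

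\end{appendices}

\end{document}
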